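# Random walks driven by conservative particle systems are diffusive in dimensions three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a uniformly elliptic random walk on $\mathbb Z^d$ whose jump probabilities are an arbitrary local function of the symmetric simple exclusion process, or of a Poisson field of independent random walks. For every $d\ge3$ and every density we prove a strong law of large numbers and a quenched invariance principle with nondegenerate covariance. We assume no smallness, drift or reversibility.

## 1. Introduction

Banerjee and Hoffman [2] proved a quenched invariance principle for a mass splitting rule driven by independent random walks on $\mathbb Z$. Their walk has an explicit invariant measure and an explicit annealed law. They raise the question of higher dimensions, and they remark that a general method for correlated dynamic environments is missing. We give such a method for the two standard conservative environments when $d\ge3$.

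### The model

The environment $\omega=(\eta_t)_{t\ge0}$ is one of the following, started from its equilibrium law $\nu$.

* **(P) Independent walks.** The law $\nu$ is i.i.d. Poisson$(\rho)$, with $\rho>0$. The particles perform independent discrete-time random walks. Their step law has finite support and invertible covariance, and may have a drift.
* **(E) Symmetric exclusion.** The law $\nu$ is i.i.d. Bernoulli$(\rho)$, with $0<\rho<1$. Each site $x$ initially carries a *label* of *colour* $\eta_0(x)$. Each edge has a Poisson clock of a fixed positive rate, and the labels at its ends are exchanged when it rings.

Fix finite sets $\Lambda,\mathcal R\subset\mathbb Z^d$. For each configuration $\xi$ on $\Lambda$, fix a probability distribution $\pi(\xi,\cdot)$ on $\mathcal R$. Write $\theta_x\eta=\eta(x+\cdot)$. Given $\omega$, the walker starts at $X_0=0$ and has transitions
$$P_\omega(X_{n+1}=x+y\mid X_n=x)=\pi\big((\theta_x\eta_n)|_\Lambda,\,y\big).$$
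Our only assumption is uniform ellipticity.

**(UE)** For some $\kappa>0$, the set $\mathcal R_0=\{y:\pi(\xi,y)\ge\kappa\text{ for all }\xi\}$ is not contained in an affine hyperplane.

Let $\mathbb P^\eta$ be the joint law of the environment and the walker given $\eta_0=\eta$. Let $\mathbb P=\int\mathbb P^\eta\,\nu(d\eta)$.

### Results

**Theorem 1.** *Let $d\ge3$ and assume (UE). In both environments there are $v\in\mathbb R^d$ and a positive definite matrix $\Sigma$ with the following properties.*

*(a) For all $\delta,K>0$,*
$$\mathbb P\Big(\max_{k\le n}|X_k-kv|>n^{1/2+\delta}\Big)=O(n^{-K}).$$
*In particular $X_n/n\to v$ almost surely.*

*(b) For almost every $\omega$, the process $N^{-1/2}(X_{\lfloor Nt\rfloor}-Ntv)_{t\ge0}$ converges in law under $P_\omega$ to Brownian motion with covariance $\Sigma$.*

In the language of [2], $P_\omega(X_n=\cdot)$ is the profile of a unit mass that is split repeatedly according to $\pi$. So every uniformly elliptic local splitting rule almost surely produces a Gaussian profile.

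The main step is a polynomial loss of memory, valid over an infinite time horizon. Write $\|\cdot\|$ for the total variation distance, and fix $\varepsilon=1/25$.

**Theorem 2.** *Under the same assumptions, let $X^{[L]}=(X_{L+k}-X_L)_{k\ge0}$. For every $K$,*
$$\nu\Big(\eta:\ \big\|\mathbb P^\eta(X^{[L]}\in\cdot)-\mathbb P(X^{[L]}\in\cdot)\big\|>L^{-\varepsilon}\Big)=O(L^{-K}).$$

### Previous results

Limit theorems for these models were first proved in perturbative regimes where the walker outruns the particles [6, 14, 16]. For nearest-neighbour walks in $d=1$, monotonicity gives a law of large numbers and an annealed central limit theorem at all but one density [10, 11, 15].

In higher dimensions, the best non-perturbative results are due to Bethuelsen and Völlering [5]. They treat (P), for rules that depend on whether the walker's site is occupied. They prove a law of large numbers for $d\ge5$ and an annealed invariance principle for $d\ge9$, and they suggest that $d\ge3$ should suffice. They do not need (UE), and they also obtain exponential large deviation bounds.

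To my knowledge, for (E) even the law of large numbers was open for general rules in every $d\ge2$. Known quenched theorems rely on special structure, as in [2], or on mixing assumptions that fail here [4, 12].

Under (UE), Theorem 1 lowers both dimension thresholds to three, replaces annealed by quenched convergence, and covers exclusion. The range $d\ge3$ is exactly the range in which the correlation decay $n^{-d/2}$ is summable. We make no claim for $d\le2$; anomalous fluctuations are predicted in $d=1$ [1]. The particular rule of [2] is not elliptic and is not a special case.

### Method

At time $n$, the initial configuration biases an observation by about $n^{-d/4}$. These biases are not summable in $d=3,4$, but their squares are. We therefore compare laws by relative entropy, in the spirit of the square-summability criterion of Johansson and Öberg [18].

The difficulty is that the bias must be controlled conditionally on everything the walker has already seen. Sections 3 and 4 do this. Section 5 shows that the walker cannot stay in atypical regions, and Section 6 proves Theorem 2. Sections 7 and 8 deduce Theorem 1.

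We borrow forced steps from Comets and Zeitouni [9], variance doubling from Ibragimov [17], and the two-walker method from [3, 7]. The analysis of two copies through their holding times follows the idea of [2].

## 2. Conventions and tools

Constants $c,C$ may change from line to line. Let $B_r=[-r,r]^d$. Estimates are asserted for large values of the scale parameter.

The walker *sees* the configuration $\theta_{X_k}\eta_k$, and this is a Markov chain. We generate step $k$ from an independent uniform variable $U_k$. For each $y\in\mathcal R_0$ we reserve an interval of length $\kappa$ on which the step is $y$, whatever the environment. Such a step is called *forced*.

A quantity is *$n$-negligible* if it is $O(n^{-K})$ for every $K$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability. Sets of configurations are measured by $\nu$.

**(N) Negligible sets.** A union of polynomially many uniformly negligible events is negligible. By Markov's inequality, a negligible event has negligible conditional probability, given any $\sigma$-field, outside a negligible event.

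Let $E$ be a negligible set of configurations. By stationarity, w.o.p. no $\theta_x\eta_s$ with $|x|\le n^C$ and integer $s\le n^C$ lies in $E$. The same then holds under $\mathbb P^\eta$ for all $\eta$ outside a negligible set.

**(L) Locality.** Suppose $\eta=\eta'$ on $B_{r^2}$. For fixed $C$, the two systems can be coupled to agree in $B_{Cr}\times[0,Cr]$ except with probability $e^{-r}$. This follows from bounded steps in (P), and from the Poisson tail of the number of jumps of a label in (E).

Consider an exceptional set defined by polynomial thresholds on the law of this region. Replace it by the set of $\eta$ such that every $\eta'$ agreeing with $\eta$ on $B_{r^2}$ is exceptional. The new set is smaller and depends only on $B_{r^2}$. Outside it, the desired bounds hold up to a factor of two. We call this *localizing* the set.

**(H) Heat kernel.** A particle or label has transition probabilities at most $Ct^{-d/2}$.

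**(NC) Negative correlation.** For symmetric exclusion started from a deterministic set, the probability that given distinct sites are all occupied is at most the product of the one-site probabilities [19, Proposition VIII.1.7]. This remains true on a deterministic, piecewise constant graph, with deterministic permutations inserted. Indeed these operations preserve the strongly Rayleigh property, which implies the inequality [8].

In particular, if two labels start at deterministic sites and later have laws $p,p'$, then
$$\mathbb P(\text{their distance is at most }r)\le\sum_{|y-y'|\le r}(p+p')(y)\,(p+p')(y')\le Cr^d(\sup p+\sup p').\tag{2.1}$$

## 3. What the walker learns about the initial configuration

Fix an integer $m$. The *probe* is the walker started from the origin at time $m$. At each time $k\ge m$ it *queries* the sites of $X_k+\Lambda$ one after another. A particle or label is *found* at the first query that hits it.

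The *record* $O_n$ consists of:

* the variables $U_k$ for $m\le k<n$;
* the result of each query before time $n$, meaning the number of newly found particles in (P), or the colour of the newly found label, if any, in (E);
* the trajectories of all found objects from their discovery until time $n$.

The record determines the probe up to time $n$, and $O_m$ is trivial. It does not contain the origins of the found objects.

Under $\mathbb P$ the record evolves by an explicit kernel $Q$. Found objects follow their usual dynamics. A new colour is Bernoulli$(\rho)$, and a number of new particles is Poisson with the mean $\lambda$ computed below. Define
$$\Delta_n(\eta)=\big\|\mathrm{Law}^\eta(O_{2n})-\mathrm{Law}^\eta(O_n)Q\big\|.$$
The second measure follows $\mathbb P^\eta$ until time $n$ and $Q$ afterwards.

**Proposition 3.** *There is $m_0$ such that $\nu(\Delta_n>n^{-1/10})$ is $n$-negligible, uniformly in $m_0\le m\le n$.*

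**Reduction to one query.** Consider a query at a time in $[n,2n)$. Let $\mathcal H$ be generated by the record just before it, together with the complete past trajectories of the objects already found. Let $\mathcal K$ be the relative entropy of the law of its result given $(\mathcal H,\eta_0)$, with respect to its law under $Q$.

All other increments of the record have the same conditional laws under $\mathbb P^\eta$ and $Q$. Pinsker's inequality, the chain rule and convexity of relative entropy give
$$2\Delta_n(\eta)^2\le\mathbb E^\eta\sum_{\text{queries in }[n,2n)}\mathcal K .$$
There are $|\Lambda|n$ queries. By Jensen's and Markov's inequalities, it suffices to prove
$$\|\mathcal K\|_{L^q(\mathbb P)}\le C_q\,n^{-5/4}\qquad\text{for every }q<\infty.\tag{3.1}$$

**Proof of (3.1) for (P).** Regard the locations of the queries as fixed. Let $s(x)$ be the probability that a particle started at $x$ avoids all earlier queries. Let $h(x)$ be the probability that it avoids them and is hit by the present one. For $m_0$ large, (H) gives
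$$s(x)\ge1-C\sum_{k\ge m}k^{-d/2}\ge\tfrac12,\qquad p(x):=\frac{h(x)}{s(x)}\le p_*:=Cn^{-d/2}.$$

Specifying $\mathcal H$ imposes just one condition on each unfound particle, namely that it avoids the earlier queries. This has two consequences.

* Given $\mathcal H$, the origins $x_i$ of the unfound particles form a Poisson process of intensity $\rho s(x)$. So the result is Poisson with mean $\lambda=\rho\sum_xh(x)\le\rho$.
* Given also $\eta_0$, the result is a sum of independent Bernoulli$(p(x_i))$ variables, with mean $\lambda'=\sum_ip(x_i)$.

We may assume $\lambda>0$. The relative entropy of Bernoulli$(p)$ with respect to Poisson$(p)$ is $p+(1-p)\log(1-p)\le p^2$. Compare the $i$-th variable with a Poisson variable of mean $p(x_i)\lambda/\lambda'$ and sum over $i$. This gives
$$\mathcal K\le p_*\lambda'+I,\qquad I=\lambda'\log(\lambda'/\lambda)-\lambda'+\lambda,$$
and this bound also holds when $\lambda'=0$.

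The exponential formula for Poisson processes and convexity give, for every real $z$,
$$\log\mathbb E[e^{z\lambda'/p_*}\mid\mathcal H]\le(\lambda/p_*)(e^z-1).$$
Chernoff's bound on both sides yields $\mathbb P(I\ge up_*\mid\mathcal H)\le2e^{-u}$. Also, $\lambda'$ has bounded moments of all orders. Thus $\|\mathcal K\|_q\le C_qn^{-d/2}$. ∎

## 4. The estimate for exclusion

Fix a query at time $\tau\in[n,2n)$, and let $G$ be the record just before it. For $t\le\tau$, let $S_t$ be the set of positions at time $t$ of the labels found before this query. Write $S_t=F_t\cup A_t$, where $F_t$ contains the labels already found by time $t$ and $A_t$ contains the others.

We use two exploration facts under $\mathbb P$.

1. Given $G$, the clocks on edges not touching $F$ are independent Poisson processes.
2. Given $\mathcal H$, the clocks on edges not touching $S$ are independent Poisson processes. The colours of the unfound labels are i.i.d. Bernoulli$(\rho)$ and independent of these clocks.

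To see this, assign colours at discovery from an independent i.i.d. list. Use one family of clocks on edges touching $F$ and an independent family on the other edges. This does not change the law, and $G$ does not depend on the second family. That proves fact 1. Revealing the trajectories in $A$ backwards from time $\tau$ inspects only clocks on edges touching $A$, which proves fact 2.

If the queried label was found before, then $\mathcal K=0$. Otherwise let $h$ be the law of its origin given $\mathcal H$. By fact 2, its colour given $(\mathcal H,\eta_0)$ has mean $\sum_xh(x)\eta_0(x)$. Hence
$$\mathcal K\le C\Big(\sum_xh(x)(\eta_0(x)-\rho)\Big)^2 .$$
By fact 2 and Hoeffding's inequality, (3.1) follows once we show that
$$\sum_xh(x)^2\le n^{-5/4}\quad\text{w.o.p.}\tag{4.1}$$

Given $G$, an unfound label performs a *$G$-walk*. It jumps across edges of the complement of $F$, it is displaced when a found label jumps onto it, and it is killed when queried. Let $p_{s,t}(x,y)$ be the kernel of this walk. The kernel is doubly substochastic. Read from $(y,t)$ to $(x,s)$, it is also the kernel of the backward motion, in which there is no killing.

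Each label is a simple random walk. So for any fixed $a>0$, w.o.p. no label that visits $B_{n^2}$ before time $2n$ moves farther than $u^{1/2+1/(8d)}$ in an interval of length $u\in[n^a,2n]$. We call this the *speed bound*. By (N), it also holds for $G$-walks conditionally on $G$, outside a negligible set of records.

**Lemma 4.** *Fix $a>0$. With overwhelming probability, at each integer time $s\le\tau$, every box of radius $R\ge n^a$ contains at most $CR^{d-1}$ points of $F_s$.*

*Proof.* Fix the box $B$. Let $\phi_t(x)$ be the probability that a simple random walk at $x$ at time $t$ is in $B$ at time $s$. The process $\sum_{x\in F_t}\phi_t(x)$ starts at zero and ends at $|F_s\cap B|$. The queries increase it by at most
$$C\sum_{j\ge0}\min(1,R^dj^{-d/2})\le CR^2.$$

Between queries it is a martingale with jumps at most one. Its predictable quadratic variation is at most $C\int\sum_{x\sim y}(\phi_t(x)-\phi_t(y))^2dt$. By the energy identity for the heat equation, this is at most $C|B|$. By Freedman's inequality [13], the martingale part exceeds $R^{d-1}$ with probability at most $\exp(-cR^{d-2})$.

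Finally, $F$ has at most $Cn$ points and w.o.p. stays in $B_{Cn}$, so a union bound applies. ∎

**Lemma 5.** *Fix $a>0$. With overwhelming probability, $p_{s,t}(x,y)\le n^a(t-s)^{-d/2}$ for all $0\le s<t\le\tau$ and all $x,y$.*

*Proof.* By substochasticity it suffices to treat integer $s,t$. We may also assume $x,y\in B_{n^2}$. Otherwise the forward or the backward walk avoids $F$ except with negligible probability, and (H) applies.

Put $T=\lfloor n^{a/(5d)}\rfloor$ and $R=T^{1/2+1/(4d)}$, so that
$$R^{d-1}T^{-d/2}\le T^{-1/4}.\tag{4.2}$$

Fix $k$. Let $Y^1,\dots,Y^k$ be $G$-walks from $(x,s)$ that are independent given $G$. They use the true clocks on edges touching $F$, and private clocks on the other edges. After being killed, each continues as an independent simple random walk.

We now average over $G$. Then each $Y^i$ is a simple random walk. Two copies can jump simultaneously only if both are alive at the same site, because an edge touching $F$ has at most one endpoint outside $F$.

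*Holding times.* Suppose that $Y^1=Y^2$ are alive at an integer time $u$, and that $F_u$ satisfies the bound of Lemma 4 at radius $R$. We claim that, with conditional probability at least $c$, they separate or die by time $u+T+1$.

While $Y^1$ is alive, it moves jointly with any found label as two labels of an exclusion process. Count the found labels within distance $r$ of $Y^1$ at time $u+T$, on the event that $Y^1$ is alive. By (2.1), the expected count is at most
$$Cr^dR^{d-1}T^{-d/2}+C\sum_{j\ge0}\min(1,r^dj^{-d/2})+o(1)\le Cr^2 .$$
The three terms come from the labels of $F_u$ within distance $R$ of $Y^1_u$, the labels found after time $u$, and the remaining labels of $F_u$.

Fix the constant $r$ so that $Cr^2<(|B_r|-1)/2$. With probability at least $1/2$, either $Y^1$ is dead or there is another site outside $F$ within distance $r$ of it.

In the second case choose such a site nearest to $Y^1$ in graph distance. A shortest path to it has its interior in $F$. Before the next query, a prescribed bounded sequence of rings brings this vacancy next to $Y^1$, and a private clock then separates the copies. This has probability at least $c$, which proves the claim.

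By repeating the claim, w.o.p. every period that two living copies spend together is shorter than $T^2$. After separating, they move independently until they meet again. By transience they never meet again with probability at least $c$. So w.o.p. there are at most $T$ such periods, of total length at most $T^3$.

*Comparison with independent walks.* Let $W^i$ follow the jumps of $Y^i$, except while $Y^i$ is alive and shares its site with another living copy. At those times $W^i$ uses fresh clocks.

The jump processes of the $W^i$ have constant rates and no common jumps. So the $W^i$ are independent simple random walks. Moreover $|W^i_t-Y^i_t|\le C_kT^3$ w.o.p. Therefore
$$\mathbb E\,p_{s,t}(x,y)^k\le\big(C_kT^{3d}(t-s)^{-d/2}\big)^k+\text{negligible}.$$
Since $k$ is arbitrary, Markov's inequality gives $p_{s,t}(x,y)\le T^{4d}(t-s)^{-d/2}$ w.o.p. A union bound finishes the proof. ∎

**Proof of (4.1).** Fix $a>0$ with $(80d^2+5)a<1/4$. Set
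$$\Theta=\lceil n^a\rceil,\quad T_0=\Theta^3,\quad r=T_0^2,\quad T_1=\Theta^{16d},\quad T=\Theta^{80d^2},\quad R=T^{1/2+1/(4d)}.$$
Then (4.2) holds again. Condition on a record $G$ that satisfies Lemmas 4 and 5 and the speed bound.

**For the rest of this proof, time runs backwards from $\tau$.** The set $F$ is now deterministic. At each integer time, at most $|\Lambda|$ labels are *released* from $F$ into $A$, at deterministic sites. By fact 1, $A$ evolves by exclusion in the complement of $F$.

Repeat the proof of Lemma 4 for $A$, with $\phi$ defined by the backward $G$-walk. By Lemma 5, the releases contribute at most $C\Theta R^2$. The energy bound is unchanged, since permuting or adding sites does not decrease $\sum_x\phi_t(x)^2$. So w.o.p., at all integer times, $S$ is *sparse*: every box of radius $R$ contains at most $C\Theta R^{d-1}$ of its points.

Let $Y$ be the path of the queried label, and let $Y'$ be a copy that is independent of $Y$ given $\mathcal H$. The two share the clocks on edges touching $S$ and use private clocks elsewhere. Given $G$, the triple $(A,Y,Y')$ is Markov. While they are apart, $Y$ and $Y'$ move as independent $G$-walks.

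Two independent $G$-walks that meet stay together until the next integer time with probability at least $c$. So by Lemma 5, from any starting sites,
$$\mathbb P(\text{they meet at some time after }j\text{ time units}\mid G)\le C\sum_{i\ge j}\Theta i^{-d/2}\le C\Theta j^{-1/2}.\tag{4.3}$$

*Claim.* Suppose $S$ is sparse at an integer time $u$. Then, with conditional probability at least $c$, the walks $Y,Y'$ never coincide from time $u+T+1$ on.

First we show that, with probability $1-o(1)$, $Y$ is farther than $r$ from $S$ at time $u+T$. We use the speed bound, Lemma 5 and (2.1), and split $S$ into four parts.

* The points of $F_{u+T}$ contribute at most $CR^{d-1}r^d\Theta T^{-d/2}$.
* The labels of $A_u$ contribute at most $C\Theta R^{d-1}r^d\Theta T^{-d/2}$.
* The labels released in $(u,u+T-T_1]$ contribute at most $C\sum_{j\ge T_1}r^d\Theta j^{-d/2}\le Cr^d\Theta T_1^{-1/2}$.
* The labels released later are within distance $T_1$ of their release sites. They contribute at most $CT_1^{d+1}\Theta T^{-d/2}$.

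All four bounds tend to zero.

Suppose this isolation occurs. With probability at least $c$, the walks are at distinct sites one time unit later, and $Y$ is still at distance at least $r/2$ from $F$. By the speed bound, $F$ stays away for a further time $T_0$. By transience of simple random walk, the two avoid each other during that time with probability at least $c$. By (4.3), a first meeting after that time has probability at most $C\Theta T_0^{-1/2}=o(1)$. This proves the claim.

Now consider a time window of length $W=\lfloor n/\Theta\rfloor$ with integer endpoints. Wait until $Y=Y'$. From the next integer time, run a *trial* of length $T+1$. Then wait again, and so on.

By the claim, w.o.p. there are at most $\Theta$ trials. In that case the walks spend time at most $\Theta(T+2)$ together. If they also meet in the second half of the window, then one of the first $\Theta$ waiting periods lasted at least $W/(4\Theta)$ and ended in a meeting. By (4.3), the expected time they spend together in the second half is at most
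$$\Theta(T+2)\cdot\Theta\cdot C\Theta(W/\Theta)^{-1/2}+\text{negligible}.\tag{4.4}$$
By (N), this bound also holds conditionally on the history at the start of the window, outside a negligible event.

Let $h_u$ be the law of $Y_u$ given $\mathcal H$. It depends only on $G$ and on the history of $A$ up to time $u$. It evolves by doubly stochastic maps on the complement of $S$. Hence
$$\sum_xh_u(x)^2=\mathbb P(Y_u=Y_u'\mid\mathcal H)$$
is nonincreasing in $u$.

Dividing (4.4) by $W/2$ shows that the conditional mean of this sum at the end of the window is at most $CT\Theta^5n^{-3/2}\le\frac12n^{-5/4}$. So each window brings the sum below $n^{-5/4}$ with conditional probability at least $1/2$. There are $\Theta$ disjoint windows in $[0,\tau]$, and $h=h_\tau$. This proves (4.1), and with it Proposition 3. ∎

## 5. Rare configurations are rarely seen

**Lemma 6.** *Let $K_0=40(d+5)$, let $r$ be large, and put $t=r^{20}$. If $E$ depends only on $B_r$ and $\nu(E)\le r^{-K_0}$, then*
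$$\nu\big(\eta:\mathbb P^\eta(\eta_t\in E)>t^{-d-2}\big)\le e^{-r}.$$

*Proof.* Write $B=B_r$. Run $r$ conditionally independent evolutions from the same $\eta_0\sim\nu$, and inspect them in turn. Call an object *old* if it lies in $B$ at time $t$ in an evolution already inspected. We reveal the origins of the old objects, and in (E) their colours.

There are at most $r^2|B|$ old objects. This is automatic in (E), and it fails with probability at most $e^{-r^2}$ in (P).

In the next evolution, the expected number of old objects that end in $B$ is at most $Cr^2|B|^2t^{-d/2}\le1/t$. By independence or (NC), the probability that at least $d+4$ of them do so is at most $t^{-d-4}$.

Condition on the arrivals of the old objects, and suppose there are fewer than $d+4$. We claim that the configuration in $B$ then has a density with respect to $\nu$ whose $L^2(\nu)$ norm is at most $C$.

* In (E), its law is $\nu$ conditioned on fewer than $d+4$ sites.
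* In (P), the other particles give independent Poisson counts with means $\rho-a_y$, where $a_y\ge0$ and $\sum_{y\in B}a_y\le Cr|B|^2t^{-d/2}\le1$. Their law has density at most $e$. Adding a bounded number of prescribed particles to $\nu$ gives a density that is a product of falling factorials of bounded total degree, and this is bounded in $L^2$.

So each evolution ends in $E$ with conditional probability at most $t^{-d-4}+C\nu(E)^{1/2}\le t^{-d-3}$. Thus
$$\int\mathbb P^\eta(\eta_t\in E)^r\,\nu(d\eta)\le t^{-(d+3)r}+e^{-r^2}.$$
Markov's inequality finishes the proof. ∎

**Lemma 7.** *For each $r$, let $E_r$ depend only on $B_r$, with $\nu(E_r)\le\varphi(r)$ for a negligible function $\varphi$. There is $r_*$, depending only on $\varphi$ and the model, with the following property. For $\eta$ outside a $t$-negligible set and for every $|z|\le t$,*
$$\mathbb P^\eta\Big(\theta_{X_t+z}\eta_t\in\bigcup_{r\ge r_*}E_r\Big)\le\frac1{10}.$$

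By reindexing, the same holds if $E_r$ depends on $B_{r^C}$ for a fixed $C$.

*Proof.* Fix $r\ge r_*$. Set $r_0=r$, $t_j=r_j^{20}$, $r_{j+1}=t_j^2$ and $E^0=E_r$. Let $E^{j+1}$ be the localization of
$$\big\{\eta:\ \mathbb P^\eta(\theta_x\eta_{t_j}\in E^j\text{ for some }|x|\le Ct_j)>1/t_j\big\},$$
where $C$ bounds the step length. The set $E^{j+1}$ depends only on $B_{r_{j+1}}$. For $r_*$ large, Lemma 6 and induction give
$$\nu(E^{j+1})\le Ct_j^de^{-r_j}\le r_{j+1}^{-K_0}.\tag{5.1}$$

Let $J$ be the first index with $t_J>t/2$, and put $s=t-\sum_{j<J}t_j\ge0$. Apply the Markov property on successive intervals of lengths $t_{J-1},\dots,t_0$. This gives
$$\mathbb P^\eta\big(\theta_{X_t+z}\eta_t\in E_r,\ \theta_{X_s+z}\eta_s\notin E^J\big)\le\sum_{j<J}2/t_j\le4r^{-20}.$$
The sum of these bounds over $r\ge r_*$ is less than $1/20$.

The union of the sets $E^J$ over all $r\ge r_*$ is $t$-negligible. Indeed, the terms with $J=0$ have total measure at most $\sum_{r>(t/2)^{1/20}}\varphi(r)$. There are at most $t$ other terms, and by (5.1) each has measure at most $Ct^d\exp(-(t/2)^{1/800})$. Now apply (N). ∎

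## 6. Proof of Theorem 2

Let
$$V=\{\eta:\Delta_n(\eta)\le2n^{-1/10}\text{ for all }n\ge m\}.$$
Localize the sets $\{\Delta_n>n^{-1/10}\}$ and apply Lemma 7. Proposition 3 is uniform in $m$, so $r_*$ does not depend on $m$. Hence for any sufficiently large fixed $m$, and for $\eta$ outside a $t$-negligible set,
$$\mathbb P^\eta(\theta_{X_t+z}\eta_t\in V)\ge9/10\qquad(|z|\le t).\tag{6.1}$$

For $\zeta\in V$ and $M\ge m$, the triangle inequality over dyadic windows gives
$$\big\|\mathrm{Law}^\zeta(O_\infty)-\mathrm{Law}^\zeta(O_M)Q\big\|\le\sum_{j\ge0}\Delta_{2^jM}(\zeta)\le CM^{-1/10}.\tag{6.2}$$
Fix $m$ once and for all, large enough that (6.1) holds and $Cm^{-1/10}\le1/4$.

**Lemma 8.** *Let $\zeta,\zeta'\in V$ and $M\ge m$. There are events $\Gamma,\Gamma'$, determined by $O_M$ and an auxiliary uniform variable, such that $\mathbb P^\zeta(\Gamma)=\mathbb P^{\zeta'}(\Gamma')\ge1/2$. The laws of the entire probe trajectory under $\mathbb P^\zeta(\cdot\mid\Gamma)$ and $\mathbb P^{\zeta'}(\cdot\mid\Gamma')$ differ by at most $CM^{-1/10}$ in total variation.*

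*Proof.* Let $\mu=\mathrm{Law}^\zeta(O_M)\wedge\mathrm{Law}^{\zeta'}(O_M)$. Since $O_m$ is trivial, (6.2) with $M=m$ shows that $\mu$ has mass at least $1/2$.

Let $\Gamma$ be the event that the auxiliary variable is below the density of $\mu$ with respect to $\mathrm{Law}^\zeta(O_M)$. Define $\Gamma'$ in the same way. By (6.2), both $\mathbb P^\zeta(O_\infty\in\cdot\,;\Gamma)$ and $\mathbb P^{\zeta'}(O_\infty\in\cdot\,;\Gamma')$ are within $CM^{-1/10}$ of $\mu Q$. ∎

**Proof of Theorem 2.** Let $M=\lfloor\sqrt L\rfloor$ and fix $y\in\mathcal R_0$. We couple the systems started from $\eta$ and $\eta'$ in trials of length $2M$. Time is measured from the start of the trial.

1. Run the two systems independently for time $M$. Check that $\zeta=\theta_{X_M+my}\eta_M$ and its counterpart $\zeta'$ both lie in $V$.
2. Use the same uniform variables for the next $m$ steps. Check that all of them force the step $y$. Given this, the two systems are probes started from $\zeta$ and $\zeta'$.
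3. Couple the two probes up to the end of the trial so that $\Gamma$ occurs exactly when $\Gamma'$ does. The trial *succeeds* if these events occur.

If a check fails, complete the trial independently. Every decision uses only information up to the end of the trial. So each system keeps its own Markov law, and we can try again after a failure.

By (6.1), a trial succeeds with probability at least $\kappa^m/3$, provided both walkers initially see configurations outside a negligible set. By (N), for $\eta,\eta'$ outside an $L$-negligible set, some trial succeeds before time $L$ w.o.p.

Condition on the index of the first successful trial and on its pair $\zeta,\zeta'$. By Lemma 8, the laws of all increments after time $L$ then differ by at most $CM^{-1/10}$. So the laws of $X^{[L]}$ under $\mathbb P^\eta$ and $\mathbb P^{\eta'}$ differ by at most $CL^{-1/20}$. Averaging over $\eta'$ proves the theorem. ∎

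## 7. Velocity and covariance

Fix a unit vector $e$, and put $Z_k=e\cdot X_k$. Let $\beta\in[0,1]$ be the infimum of those $u>0$ for which there is a bounded sequence $(w_n)$ with
$$\mathbb P\Big(\max_{k\le n}|Z_k-kw_n|>n^u\Big)\to0.$$

**Lemma 9.** *If $u>\beta$, the sequence $(w_n)$ can be chosen so that this probability is negligible.*

*Proof.* The case $u>1$ is trivial. Otherwise take $\beta<u'<u$, and take a sequence $(w_n)$ that works for $u'$. Theorem 2 with $L=\lfloor n^{u'}\rfloor$ gives
$$\mathbb P^\eta\Big(\max_{k\le n}|Z_k-kw_n|>Cn^{u'}\Big)\le\tfrac12$$
for $\eta$ outside a negligible set.

Restart the walk each time its deviation exceeds $Cn^{u'}$. A total deviation of $n^u$ requires at least $cn^{u-u'}$ restarts. By the strong Markov property and (N), this has negligible probability. ∎

By (N), the same bound holds for the walk restarted at any time up to $n^C$.

**Lemma 10.** *We have $\beta>0$.*

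*Proof.* Suppose $\beta=0$. Then $\operatorname{Var}Z_N\le N^{o(1)}$ by Lemma 9.

By (UE), choose $y,y'\in\mathcal R_0$ with $e\cdot y\ne e\cdot y'$. Let $M=\lfloor\sqrt N\rfloor$, and divide $[0,N]$ into intervals of length $2M$. Let $s$ be the midpoint of one of them. By (6.1), Lemma 9 and (N), with probability at least $1/2$ the history up to time $s$ has both of the following properties.

* The configurations $\theta_{X_s+my}\eta_s$ and $\theta_{X_s+(m-1)y+y'}\eta_s$ lie in $V$.
* The bound $|Z_N-Z_s-(N-s)w_N|\le N^{1/100}$ holds with overwhelming conditional probability.

Given such a history, consider two events. In the first, the next $m$ steps are forced to be $y,\dots,y$, and the event $\Gamma$ of Lemma 8 occurs. In the second, they are forced to be $y',y,\dots,y$, and $\Gamma'$ occurs.

Both events are determined by time $s+M$, once the auxiliary variables are included in the filtration. Each has conditional probability at least $\kappa^m/2$. By Lemma 8, the conditional means of $Z_N$ on these two events differ by at least
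$$|e\cdot(y-y')|-CN^{1/100}M^{-1/10}\ge c.$$

So the increment of the Doob martingale of $Z_N$ over $[s,s+M]$ has variance at least $c$. Summing over the intervals gives $\operatorname{Var}Z_N\ge c\sqrt N$, a contradiction. ∎

Let $\widetilde X$ be the concatenation of independent copies of $(X_k)_{k\le n}$ under $\mathbb P$. Put $\widetilde Z=e\cdot\widetilde X$.

**Lemma 11.** *Let $\beta\le u\le1$, $\delta=\varepsilon u/20$ and $N\le2n^{1+\delta}$. There is a coupling such that*
$$\mathbb P\Big(\max_{k\le N}|X_k-\widetilde X_k|>Cn^{u/2+\delta}\Big)\le Cn^{-9\delta},\qquad\|Z_N-\widetilde Z_N\|_{L^2}\le Cn^{u-3\delta}.$$

*Proof.* There are $J\le3n^\delta$ blocks of length $n$. Discard the first $L=\lfloor n^{u/2}\rfloor$ steps of each block. By Theorem 2, (N) and the Markov property, the joint law of the remaining pieces is within $CJL^{-\varepsilon}\le Cn^{-9\delta}$ of the product law. The discarded steps contribute at most $CJL$. This proves the first bound.

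By Lemma 9, $|Z_N-\widetilde Z_N|\le CJn^{u+\delta/2}$ w.o.p. So the $L^2$ error is at most
$$CJL+Cn^{-9\delta/2}Jn^{u+\delta/2}\le Cn^{u-3\delta}.$$
∎

**The exponent.** Put $a_n=\mathbb EZ_n/n$ and $\sigma_n^2=\operatorname{Var}Z_n/n$. Apply Lemma 11 with $u=\beta$ and $n=\lceil N^{1/(1+\delta)}\rceil$.

By Lemma 9, the deviations of $\widetilde Z$ from slope $a_n$ within blocks are at most $n^{\beta+o(1)}$. Kolmogorov's inequality controls the sums of complete blocks. We obtain
$$\operatorname{Var}Z_n\le n^{2b+o(1)}\quad\Longrightarrow\quad(1+\delta)\beta\le\max(b+\delta/2,\ \beta),\qquad\delta=\varepsilon\beta/20.\tag{7.1}$$
Lemma 9 allows $b=\beta$. Hence $\beta\le1/2$.

**Convergence of the moments.** Let $u\in[\beta,1/2]$ and $\delta=\varepsilon u/20$. Lemma 11 with $N=2n$ gives
$$|a_{2n}-a_n|\le Cn^{u-1-3\delta},\qquad|\sigma_{2n}-\sigma_n|\le Cn^{u-1/2-3\delta}.$$
So both quantities converge along every sequence $(2^jn)_{j\ge0}$.

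Lemma 11 also gives $a_N-a_n\to0$ and $\sigma_N-\sigma_n\to0$, uniformly for $N\in[n^{1+\delta},2n^{1+\delta}]$. Here we use that a block, complete or not, has variance at most $n^{1+o(1)}$. Any fixed dyadic sequence meets this interval for all large $n$, so the limits do not depend on the sequence. Call them $a$ and $\sigma$. Then
$$|a_n-a|\le Cn^{u-1-3\delta},\qquad|\sigma_n-\sigma|\le Cn^{u-1/2-3\delta}.\tag{7.2}$$

**Nondegeneracy.** Suppose $\sigma=0$. Then (7.2) with $u=\beta$ allows $b=\beta-3\delta$ in (7.1). This gives $(1+\delta)\beta\le\beta$, contradicting Lemma 10. So $\sigma>0$.

**Conclusions.** Since $e$ was arbitrary, $\mathbb EX_n/n\to v$ and $\operatorname{Cov}(X_n)/n\to\Sigma$, with $\Sigma$ positive definite. Lemma 9, the bound $\beta\le1/2$ and (7.2) prove **Theorem 1(a)**.

Next combine Theorem 1(a), (7.2), and Theorem 2 with $L=\lfloor n^{1/4}\rfloor$. They give an $\alpha\in(0,\varepsilon)$ such that, for $\eta$ outside an $n$-negligible set,
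$$|\mathbb E^\eta X_n-nv|\le n^{1/2-\alpha},\qquad|\operatorname{Cov}^\eta(X_n)-n\Sigma|\le n^{1-\alpha}.\tag{7.3}$$

Finally, apply Lemma 11 with $u=1/2$ and $n=\lceil N^{1/(1+\delta)}\rceil$. The centred blocks of $\widetilde X$ are independent, and w.o.p. they have size $o(\sqrt N)$. By (7.2), centring by $v$ instead of their mean costs $o(\sqrt N)$ in total. Donsker's theorem for triangular arrays gives the invariance principle under $\mathbb P$.

## 8. The quenched invariance principle

Let $X,X'$ be two walkers in the same environment, independent given $\omega$. Since $d\ge3$, there is a unit vector $e$ orthogonal both to $v$ and to the drift of the particles. Set
$$D_k=e\cdot(X_k-X'_k),\qquad\delta=\alpha/20.$$
We will show that $|D|$ is usually large, so that the two walkers are nearly independent.

### 8.1 Distant walkers

Consider the slab $\{x:|x\cdot e|<n^{1/2+\delta}/2\}$. The *slab walk* uses the same uniform variables as $X$, but in a modified environment. In (P) we delete the particles that start outside the slab. In (E) we delete the clocks on edges not contained in the slab.

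Call $\eta$ *$n$-regular* if (7.3) holds and if, with $\mathbb P^\eta$-probability at least $1-n^{-10}$, both of the following occur:

* $\max_{k\le n}|X_k-kv|\le n^{1/2+\delta/2}$;
* $X$ agrees with the slab walk up to time $n$.

Particles and labels move diffusively in the direction $e$. So the irregular configurations form a negligible set. We localize this set, and all exceptional sets defined below. This changes only constants.

Suppose that $|D|\ge n^{1/2+\delta}$ and that both walkers see $n$-regular configurations. Their slabs are disjoint, so their slab walks are independent given the present state. Therefore
$$\text{the law of their next }n\text{ steps is within }Cn^{-10}\text{ of the product of its marginals.}\tag{8.1}$$

When $|D|=r$ is large, a *move* consists of $n(r)=\lfloor r^{2/(1+2\delta)}\rfloor$ steps. Write $n=n(r)$, and suppose both walkers see $n$-regular configurations. By (7.3) and (8.1), the change $H$ in $D$ satisfies
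$$|\mathbb EH|\le Cn^{1/2-\alpha},\qquad\mathbb E[H^2;\,|H|\le r/2]\ge cn.$$
Moreover, except with probability $Cn^{-10}$, $D$ stays within $r/2$ of its initial value throughout the move.

Let $f(x)=|x|^{3/2}$. Convexity and Taylor's formula give
$$\mathbb E[f(D+H)-f(D)]\ge cnr^{-1/2}-Cr^{1/2}n^{1/2-\alpha}\ge c'nr^{-1/2}.\tag{8.2}$$
The last step uses $r\le Cn^{1/2+\delta}$ and $\delta<\alpha$.

### 8.2 The walkers separate

**Lemma 12.** *There is $C_1$ with the following property. If both walkers see configurations outside an $R$-negligible set, then w.o.p. $|D|$ reaches $R$ within time $R^{C_1}$.*

*Proof. Doubling the distance.* Let $\mathcal N_r$ be the set of $\eta$ for which the following has $\mathbb P^\eta$-probability greater than $1/r$: some $\theta_x\eta_s$, with integer $s\le r^3$ and $|x|\le Cr^3$, fails to be $n$-regular for some $n\in[n(r/2),n(2r)]$. By (N), this set is $r$-negligible.

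Suppose that $r\le|D|<2r$ and that both walkers see configurations outside $\mathcal N_r$. Make moves, and stop as soon as one of the following happens:

* a move ends with $|D|\notin(r/2,2r)$;
* a move ends after time $r^3/2$;
* the next move would start from an irregular configuration.

The final $|D|$ is at most $3r$, except on an event that contributes $o(1)$ to $\mathbb Ef(D)$. So by (8.2) the expected duration is $O(r^2)$. The last two reasons for stopping therefore have probability $O(1/r)$. Optional stopping gives
$$r^{3/2}\le(r/2)^{3/2}+(3r)^{3/2}\big(\mathbb P(\text{final }|D|\ge2r)+o(1)\big).$$
Thus $|D|$ reaches $2r$ within time $r^3$ with probability at least some $c_0>0$.

*Escaping from small distances.* Choose $K$ with $2^{-K}\le c_0/2$. Let
$$E_r=\big\{\eta:\ \mathbb P^\eta(\theta_x\eta_s\in\mathcal N_r\text{ for some integer }s\le r^3\text{ and some }|x|\le Cr^3)>r^{-K}\big\}.$$
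These sets are negligible. Fix a large constant $r_0$, and wait for time $R$. By Lemma 7, with probability at least $4/5$ both walkers then see configurations outside $\bigcup_{r\ge r_0}E_r$.

By (UE), we can now force at most $Cr_0$ steps of each walker so that $|D|\ge r_0$ afterwards. This has probability at least $c$, and conditioning on it does not change the law of the environment.

Under this conditioning, let $p_j$ be the probability that the first $j$ doublings succeed, bringing $|D|$ to at least $r_j=2^jr_0$. The forced steps and these doublings take time at most $r_j^3$. Hence
$$p_0=1,\qquad p_{j+1}\ge c_0\big(p_j-Cr_j^{-K}\big).$$
For $r_0$ large, induction gives $p_j\ge(c_0/2)^j$.

So one attempt, of duration at most $CR^3$, reaches $R$ with probability at least $R^{-C_2}$ for some constant $C_2$. Make $R^{C_2+1}$ attempts and use (N). ∎

**Lemma 13.** *For $N^{1/4}\le r\le N^{1/2}$,*
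$$\mathbb E\,\#\{k\le N:|D_k|\le r\}\le r^{1/2}N^{3/4+o(1)}.$$

*Proof.* Let $R=\lceil N^{1/(8C_1)}\rceil$. When $|D|\ge R$, make a move as in Section 8.1. When $|D|<R$, let a move consist of running until $|D|\ge2R$, for at most $(2R)^{C_1}\le Cr^{1/2}$ steps. By Lemma 12, a move of this second kind increases $f(D)$ by at least one in expectation.

Stop at the end of the first move that ends after time $N$. Stop earlier if a move would start with $|D|>N^{1/2+\delta}$, or from an exceptional configuration. All scales involved are at least a fixed power of $N$, so stopping early has negligible probability. The stopping time is at most $2N$.

Every move has nonnegative expected gain in $f(D)$. A move that starts from $|D|\le2r$ has expected gain at least $cr^{-1/2}$ times its maximal duration. By Theorem 1(a), the total expected gain is at most $N^{3/4+o(1)}$. So these moves have expected total duration at most $r^{1/2}N^{3/4+o(1)}$.

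A move that starts from $|D|>2r$ enters $[-r,r]$ with probability at most $Cn(2r)^{-10}$. All such moves together contribute $o(1)$. ∎

### 8.3 Proof of Theorem 1(b)

Let $X^N\in C([0,1],\mathbb R^d)$ be the linear interpolation of $k/N\mapsto N^{-1/2}(X_k-kv)$. We claim that for every bounded Lipschitz function $\Phi$,
$$\operatorname{Var}\big(E_\omega\Phi(X^N)\big)\le C_\Phi N^{-c}.\tag{8.3}$$

Put $n=\lceil N^{1/(1+4\delta)}\rceil$, $J=\lceil N/n\rceil$ and $L=\lfloor n^{1/4}\rfloor$. For $0\le j<J$, let $I_j$ be the indicator of $|D_{jn}|<n^{1/2+\delta}$.

With overwhelming probability, $|D|\le2n^{1/2+\delta}$ throughout every block with $I_j=1$. So Lemma 13 gives
$$n\,\mathbb E\sum_{j<J}I_j\le N^{1+o(1)}n^{-\delta/2}.\tag{8.4}$$

Define the pieces
$$\xi_j=(X_{jn+L+k}-X_{jn+L}-kv)_{0\le k\le n-L},$$
and define $\xi'_j$ from $X'$ in the same way. Let $\mu$ be the law of $\xi_0$ under $\mathbb P$. If $I_j=0$, set $\xi''_j=\xi'_j$. If $I_j=1$, let $\xi''_j$ be a fresh independent sample from $\mu$.

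By Theorem 2 and (8.1), the conditional law of $(\xi_j,\xi''_j)$ given the past is within $CL^{-\varepsilon}$ of $\mu\otimes\mu$, outside a negligible event. So the whole array is within $CJL^{-\varepsilon}\le N^{-c}$ of an i.i.d. array.

Concatenate the pieces, pausing for the first $L$ steps of each block. This gives three paths $\widehat X,\widehat X',\widehat X''$. The first two are within $CJL\le N^{1/2-c}$ of the centred walks.

At block ends, $\widehat X'-\widehat X''$ is a sum of terms that vanish unless $I_j=1$. By (7.3), outside negligible events these terms have conditional mean $O(n^{1/2-\alpha})$ and conditional second moment $O(nI_j)$. Doob's inequality, Theorem 1(a) and (8.4) give
$$\mathbb E\max_{k\le N}|\widehat X'_k-\widehat X''_k|\le C\Big(n\,\mathbb E\sum_jI_j\Big)^{1/2}+CJn^{1/2-\alpha}+n^{1/2+o(1)}\le N^{1/2-c}.$$

Let $\phi_N$ be the mean of $\Phi$ on the rescaled concatenation of i.i.d. $\mu$-pieces. We have shown that
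$$\mathbb E\,\Phi(X^N)=\phi_N+O(N^{-c}),\qquad\mathbb E\big[\Phi(X^N)\Phi(X'^N)\big]=\phi_N^2+O(N^{-c}).$$
The second expectation is the second moment of $E_\omega\Phi(X^N)$. This proves (8.3).

We finish as in [7]. Take a countable convergence-determining family of functions $\Phi$. Combine (8.3), the Borel–Cantelli lemma and the annealed invariance principle. For almost every $\omega$, and every rational $b>1$, the $P_\omega$-law of $X^N$ converges to that of the Brownian motion along $N=\lfloor b^k\rfloor$.

For general $N$, let $N'$ be the next term of this sequence. Then
$$X^N(t)=\sqrt{N'/N}\;X^{N'}(tN/N'),\qquad1\le N'/N\le b+o(1).$$
Letting $b\downarrow1$ and using the continuity of Brownian paths gives convergence along all $N$. Convergence on any bounded time interval follows by rescaling. ∎

## References

1. L. Avena, P. Thomann. Continuity and anomalous fluctuations in random walks in dynamic random environments: numerics, phase diagrams and conjectures. *J. Stat. Phys.* 147 (2012).
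2. S. Banerjee, C. Hoffman. Random mass splitting and a quenched invariance principle. arXiv:1309.0768.
3. N. Berger, O. Zeitouni. A quenched invariance principle for certain ballistic random walks in i.i.d. environments. *In and Out of Equilibrium 2*, Birkhäuser (2008).
4. S. A. Bethuelsen, F. Völlering. Absolute continuity and weak uniform mixing of random walk in dynamic random environment. *Electron. J. Probab.* 21 (2016).
5. S. A. Bethuelsen, F. Völlering. Random walks on random walks: non-perturbative results in high dimensions. arXiv:2411.13926.
6. O. Blondel, M. Hilário, R. dos Santos, V. Sidoravicius, A. Teixeira. Random walk on random walks: higher dimensions. *Electron. J. Probab.* 24 (2019).
7. E. Bolthausen, A.-S. Sznitman. On the static and dynamic points of view for certain random walks in random environment. *Methods Appl. Anal.* 9 (2002).
8. J. Borcea, P. Brändén, T. M. Liggett. Negative dependence and the geometry of polynomials. *J. Amer. Math. Soc.* 22 (2009).
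9. F. Comets, O. Zeitouni. A law of large numbers for random walks in random mixing environments. *Ann. Probab.* 32 (2004).
10. G. Conchon-Kerjan, D. Kious, P.-F. Rodriguez. Sharp threshold for the ballisticity of the random walk on the exclusion process. arXiv:2409.02096.
11. G. Conchon-Kerjan, T. Palaniappan. Law of large numbers for a random walk on dynamic environments with drift. arXiv:2605.26869.
12. D. Dolgopyat, G. Keller, C. Liverani. Random walk in Markovian environment. *Ann. Probab.* 36 (2008).
13. D. Freedman. On tail probabilities for martingales. *Ann. Probab.* 3 (1975).
14. M. Hilário, F. den Hollander, R. dos Santos, V. Sidoravicius, A. Teixeira. Random walk on random walks. *Electron. J. Probab.* 20 (2015).
15. M. Hilário, D. Kious, A. Teixeira. Random walk on the simple symmetric exclusion process. *Comm. Math. Phys.* 379 (2020).
16. F. Huveneers, F. Simenhaus. Random walk driven by the simple exclusion process. *Electron. J. Probab.* 20 (2015).
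17. I. A. Ibragimov. A note on the central limit theorem for dependent random variables. *Theory Probab. Appl.* 20 (1975).
18. A. Johansson, A. Öberg. Square summability of variations of $g$-functions and uniqueness of $g$-measures. *Math. Res. Lett.* 10 (2003).
19. T. M. Liggett. *Interacting Particle Systems*. Springer (1985).
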